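\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\virr}{virr}

\title[Toroidal pairs with numerically flat log cotangent bundle]
{Complete toroidal pairs with numerically flat log cotangent bundle}
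\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete toroidal pair of any characteristic has numerically flat log cotangent bundle if and only if a finite \'etale cover of it is a toric fibration over an abelian variety.
This removes global $F$-splitting, projectivity and smoothness from a theorem of Ejiri and Yoshikawa.
We deduce several characterizations of complete toric varieties.
We also show that, in every positive characteristic, the theorem does not extend from toroidal to log canonical pairs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flatness of log cotangent bundles}
A vector bundle on a complete variety is called \emph{numerically flat} when it is nef and has nef dual.
Over $\mathbb C$, the projective manifolds with numerically flat tangent bundle are the \'etale quotients of abelian varieties.
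They are the bases in the structure theorem of Demailly--Peternell--Schneider \cite{DPS94}.
For a pair $(X,D)$, the role of abelian varieties is taken by toric fibrations over them (Definition~\ref{defn:toric}).
Winkelmann \cite{Win04} described the complex projective normal crossing pairs with $\Omega_X(\log D)$ free, and the numerically flat case follows from the work of Druel and Lo Bianco \cite{DL22}.

In positive characteristic, the corresponding theorems were obtained under a hypothesis on the Frobenius morphism.
Mehta and Srinivas \cite{MS87} treated ordinary varieties with free tangent bundle.
Achinger--Witaszek--Zdanowicz \cite{AWZ21} treated globally $F$-split pairs whose log cotangent bundle is free on an \'etale cover.
Ejiri and Yoshikawa \cite[Theorem~1.4]{EY23} then showed that two conditions on a smooth projective variety $X$ with a normal crossing divisor $D$ are equivalent:
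\begin{enumerate}
\item[(a)] a finite \'etale cover of $(X,D)$ is a toric fibration over an \emph{ordinary} abelian variety;
\item[(b)] $\Omega_X(\log D)$ is numerically flat and $X$ is \emph{globally $F$-split}.
\end{enumerate}
For $D=0$, Langer \cite{Lan26} recently replaced numerical flatness by weak positivity of $\Omega_X$ on a big open subset, still assuming $F$-splitting.

The published results without $F$-splitting are partial.
Ejiri and Yoshikawa settled the case of separably rationally connected $X$ \cite[Theorem~1.5]{EY23}.
R\"ossler and Schr\"oer \cite{RS25} proved that a variety with free tangent bundle has an \'etale cover whose Albanese fibers have $b_1=0$.
They also obtained a cover by an abelian variety when the variety lifts projectively to characteristic zero and $p$ is large compared with the dimension.
This leads to the following problem, whose case $D=0$ is a question of Kanemitsu and Watanabe \cite{KW23}.

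\begin{question}\label{ques}
Does the numerical flatness of $\Omega_X(\log D)$ alone imply that a finite \'etale cover of $(X,D)$ is a toric fibration over an abelian variety?
\end{question}

\subsection{Toric fibrations without Frobenius splitting}
Our main theorem gives a positive answer.
Since the fiber of a toric fibration may be singular and non-projective, we work with complete toroidal pairs (Definition~\ref{defn:toroidal}).
Every normal crossing pair is toroidal.

\begin{thm}\label{thm:main}
Let $(X,D)$ be a complete toroidal pair over an algebraically closed field of any characteristic.
The following conditions are equivalent:
\begin{enumerate}
\item there are a finite \'etale cover $f\colon Y\to X$, an abelian variety $A$ and a toric fibration $Y\to A$ whose toric boundary is $f^*D$;
\item $\Omega_X(\log D)$ is numerically flat.
\end{enumerate}
\end{thm}

If $X$ is globally $F$-split, then so are $Y$ and $A$, and we recover (b)$\Rightarrow$(a).
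In that case $\Omega_X(\log D)$ turns out to be free on an \'etale cover.
This is false in general, so Theorem~\ref{thm:main} cannot be reduced by \'etale covers to a statement about free bundles.
For example, let $L$ have degree one on a supersingular elliptic curve, let $X=\mathbb P(\sO\oplus L)$, and let $D$ be the sum of the two natural sections.
Then $\Omega_X(\log D)$ is the pullback of the Atiyah extension of $L$.
It remains non-split on every \'etale cover, because these covers have degree prime to $p$.

The next theorem extends \cite[Theorems~1.5 and~1.6]{EY23}.
It needs neither separability nor $F$-splitting.

\begin{thm}\label{thm:toric}
Let $(X,D)$ be a complete toroidal pair over an algebraically closed field, with $\Omega_X(\log D)$ numerically flat.
The following conditions are equivalent:
\begin{enumerate}
\item $X$ is a toric variety and $D$ is its toric boundary;
\item $X$ is rationally chain connected;
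\item the \'etale fundamental group of $X$ is finite;
\item $\chi(X,\sO_X)\neq0$.
\end{enumerate}
\end{thm}

Over $\mathbb C$, Druel and Lo Bianco also allow log canonical pairs on varieties of klt type \cite[Theorem~6.1]{DL22}.
No such extension of Theorem~\ref{thm:main} exists in positive characteristic.

\begin{thm}\label{thm:example}
In every characteristic $p>0$ there is a normal projective surface $X$, whose only singularity is a rational double point of type $A_{p-1}$, and a simple normal crossing divisor $D\subset X_{\mathrm{reg}}$ with the following properties.
The bundle $\Omega_{X_{\mathrm{reg}}}(\log D)$ is free, and condition \textup{(1)} of Theorem~\ref{thm:main} fails.
\end{thm}

The essential case of Theorem~\ref{thm:main} is that of a smooth projective pair over $\overline{\F}_p$ all of whose \'etale covers have trivial Albanese variety.
We must show that such a pair is toric, and we do so by studying Nori's fundamental group scheme $\pi$ of $X$.
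First, the torsors attached to the finite quotients of $\pi$ are smooth.
From this we deduce that the identity component $\pi^0$ is nilpotent modulo a finite subgroup.
Next, a count of sections along the diagonal and the graph of Frobenius controls the \'etale part of $\pi$, and shows that the abelianization of $\pi^0$ has finite exponent.
If $D=0$ and $\dim X>0$, this would make an ample class infinitely $p$-divisible.
If $D\ne0$, restriction to a minimal stratum shows that $\pi^0$ is finite, and the residues along $D$ then produce a Frobenius splitting.

Several ideas come from earlier work.
The passage to a finite field, where there are finitely many numerically flat bundles of each rank, is the strategy of \cite{EY23}.
The reduction along the Albanese morphism is parallel to the one in \cite{RS25}.
The count of sections is inspired by Stepanov's method \cite{Bom74} and by the approach to weak Lefschetz theorems in \cite{NR98}.
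The treatment of non-projective varieties is a logarithmic version of the projectivity of Moishezon manifolds with nef tangent bundle \cite{DPS94}.

\section{Preliminary}

Varieties are integral and separated over an algebraically closed field $k$.
An \emph{\'etale cover} is a finite \'etale morphism of varieties.
For a smooth projective variety $X$, we write $\irr(X)=b_1(X)/2$ for the dimension of its Albanese variety.
We write $\virr(X)$ for the supremum of $\irr(Y)$ over all \'etale covers $Y\to X$.
It does not change when $X$ is replaced by an \'etale cover.

\subsection{Numerically flat bundles and fundamental group schemes}\label{ss:nf}
We use the following facts freely; see \cite[Sections~4--6]{Lan11}.
Numerical flatness is preserved by pullbacks, and can be checked after a surjective morphism of complete varieties.
Numerically flat bundles are closed under tensor products, duals and extensions, and under kernels, images and cokernels of homomorphisms between them.
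They form a neutral Tannakian category.
In particular, a numerically flat subsheaf of $\sO_X\otimes_kV$ is of the form $\sO_X\otimes_kV'$.
Also, linearly independent sections of a numerically flat bundle are independent at every point.

On a smooth projective variety $X$, numerically flat bundles are slope semistable and have numerically trivial Chern classes.
Hence those of a given rank form a bounded family \cite{Lan04}.
If $f\colon Y\to X$ is an \'etale cover or a torsor under a finite group scheme, then $f_*\sO_Y$ is numerically flat, so
\begin{equation}\label{eq:chi}
\chi(Y,\sO_Y)=\deg f\cdot\chi(X,\sO_X).
\end{equation}
For \'etale covers, \eqref{eq:chi} holds on all complete varieties \cite[Example~18.3.9]{Ful98}.

Now let $k=\overline{\F}_p$, and let $X$ be smooth and projective.
Choose $\F_q$ over which $X$ and a point $x\in X$ are defined.
By boundedness, there are only finitely many numerically flat bundles of each rank over a given finite field.
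Their Frobenius pullbacks therefore repeat, and they are essentially finite by \cite{LS77}.
Thus the Tannaka group of the numerically flat bundles is Nori's fundamental group scheme $\pi=\pi(X)=\pi(X,x)$ \cite{Nor82}.
It is a profinite group scheme defined over $\F_q$, and
\begin{equation}\label{eq:finite}
\text{$\pi$ has finitely many representations over $\F_q$ of each dimension,}
\end{equation}
up to isomorphism.
Its finite quotients $G$ correspond to the pointed $G$-torsors $P\to X$ with $H^0(P,\sO_P)=k$.
As $k$ is perfect, $\pi=\pi^0\rtimes\Gamma$, where $\pi^0$ is the identity component and $\Gamma=\pi(k)$ is the \'etale fundamental group.
We denote by $\Phi$ the $q$-power Frobenius endomorphism of a group scheme defined over $\F_q$.
It is nilpotent on every finite connected group scheme, and on $\Gamma$ it agrees with the action of the Frobenius element of $\mathrm{Gal}(k/\F_q)$.

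\begin{lem}\label{lem:comm}
Let $Y$ be smooth and projective with $\irr(Y)=0$.
Then the finite commutative group schemes $G$ admitting a $G$-torsor $P\to Y$ with $H^0(P,\sO_P)=k$ have bounded order.
\end{lem}

\begin{proof}
The torsor corresponds to a homomorphism from the Cartier dual $G^\vee$ to the finite group scheme $\Pic^\tau_Y$ \cite[III, Proposition~4.16]{Mil80}.
If $K$ is its kernel, then $P$ has the trivial $K^\vee$-torsor as a quotient.
Since $H^0(P,\sO_P)=k$, the kernel is trivial.
\end{proof}

\subsection{Toroidal pairs and toric fibrations}

\begin{defn}\label{defn:toroidal}
A \emph{toroidal pair} $(X,D)$ is a normal variety with a reduced divisor which is \'etale locally isomorphic to a toric variety with its toric boundary.
We denote by $\Omega_X(\log D)$ the reflexive sheaf of logarithmic $1$-forms.
It is locally free, and its dual is denoted by $T_X(-\log D)$.
\end{defn}

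\begin{defn}[{\cite[Definition~2.1.1]{AWZ21}}]\label{defn:toric}
A \emph{toric fibration} is a morphism $Y\to S$, with an action of an $S$-torus, which \'etale locally on $S$ is the product of $S$ and a toric variety.
Its \emph{toric boundary} is the reduced complement of the relative open orbit.
A \emph{toric pair} is a toric variety with its toric boundary.
\end{defn}

Over a normal variety $S$, the torus becomes a split torus $T$ on an \'etale cover.
There the fibration has the form $\mathcal P\times^TF$, with $\mathcal P$ a $T$-torsor and $F$ a toric variety \cite[Lemma~2.1.2]{AWZ21}.

\begin{thm}[{\cite[Theorem~5.1.1 and \S4.3]{AWZ21}}]\label{thm:AWZ}
\leavevmode
\begin{enumerate}
\item Let $(X,D)$ be a projective normal crossing pair in characteristic $p>0$.
If $X$ is globally $F$-split and $\Omega_X(\log D)$ is free, then an \'etale cover of $(X,D)$ is a toric fibration over an abelian variety, with its toric boundary.
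\item A smooth projective family with a relative normal crossing divisor over a connected noetherian base is a toric fibration, with its toric boundary, as soon as one geometric fiber is a toric pair.
\end{enumerate}
\end{thm}

\subsection{Flat pairs}
Let $(X,D)$ be a simple normal crossing (snc) pair.
A \emph{stratum} is a connected component of an intersection of components of $D$; this includes $X$ itself.
Let $\delta(X,D)$ be the smallest dimension of a stratum.
It is invariant under \'etale covers.
On a stratum $Z$ of codimension $r$, the components of $D$ not containing $Z$ cut out an snc divisor $D_Z$, and residues give an exact sequence
\begin{equation}\label{eq:strata}
0\to\Omega_Z(\log D_Z)\to\Omega_X(\log D)|_Z\to\sO_Z^{\oplus r}\to0.
\end{equation}

\begin{defn}
A \emph{flat pair} is a smooth projective variety $X$ with an snc divisor $D$ such that $\Omega_X(\log D)$ is numerically flat.
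\end{defn}

By \eqref{eq:strata}, the strata $(Z,D_Z)$ of a flat pair are flat pairs.

\begin{lem}\label{lem:param}
Let $(X,D)$ be an snc pair, and let $x_1,\dots,x_r$ be local equations of the components of $D$ through a closed point $x$.
Suppose that $a_1,\dots,a_s\in\mathfrak m_x$ have independent differentials in $\Omega_X(\log D)\otimes k(x)$.
Then $x_1,\dots,x_r,a_1,\dots,a_s$ is part of a regular system of parameters.
\end{lem}

\begin{proof}
The $dx_j$ are independent in $\Omega_X\otimes k(x)$ and map to zero in $\Omega_X(\log D)\otimes k(x)$.
\end{proof}

\begin{lem}\label{lem:alb}
Let $(X,D)$ be a flat pair.
The Albanese morphism $a\colon X\to A$ has connected fibers and is smooth and surjective on every stratum.
Each closed fiber $(F,D|_F)$ is a flat pair with $\delta(F,D|_F)=\delta(X,D)-\irr(X)$.
In particular, $\virr(X)\le\delta(X,D)$.
\end{lem}

\begin{proof}
By Igusa's theorem \cite{Igu55}, the map $H^0(A,\Omega_A)\to H^0(X,\Omega_X)$ is injective.
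Hence $a^*\Omega_A$ is a subbundle of $\Omega_X(\log D)$ with numerically flat quotient.
By Lemma~\ref{lem:param}, every stratum is smooth over $A$, and so it surjects onto $A$.
The Stein factorization of $a$ is \'etale over $A$.
It is thus an abelian variety, and equals $A$ by the universal property.
The assertions on $F$ follow.
They give $\irr(X)\le\delta(X,D)$, and the same applies to every \'etale cover.
\end{proof}

\section{Fundamental group schemes of flat pairs}\label{sec:pi}

In this section $k=\overline{\F}_p$, and $(X,D)$ is a flat pair of dimension $n$.
We keep the notation of \S\ref{ss:nf}.
We fix a very ample line bundle $L$ defined over $\F_q$, and denote by $\varphi\colon X\to X$ the $k$-linear $q$-power Frobenius.

\subsection{Smoothness of torsors}

\begin{prop}\label{prop:torsor}
Let $G$ be a finite quotient of $\pi$, and let $f\colon P\to X$ be the corresponding torsor.
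\begin{enumerate}
\item The inverse image of every stratum is smooth, and $(P,f^*D)$ is a flat pair.
\item We have $\dim\Lie G\le n$ and $\virr(P)=\virr(X)$.
\item The homomorphism $\pi(P)\to\pi$ is a closed immersion into $\ker(\pi\to G)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For a normal subgroup $N\subset G$, we can factor $f$ into the torsors $P\to P/N\to X$.
By induction on $|G|$, we may assume that $G$ is simple.
The \'etale case is clear, so we assume that $G$ has height one.
Put $s=\dim\Lie G$ and $E=f_*\sO_P$.
The $p$-th power of a local section of $E$ is $G$-invariant, and $\sO(G)\simeq k[u_1,\dots,u_s]/(u_i^p)$.
So near any closed point $y\in X$ we have
\begin{equation}\label{eq:local}
E=\sO_X[u_1,\dots,u_s]/(u_1^p-a_1,\dots,u_s^p-a_s),\qquad a_i\in\mathfrak m_y.
\end{equation}
We shall show that the $da_i$ form a local basis of a trivial subbundle of $\Omega_X(\log D)$.

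Let $F$ be the absolute Frobenius of $X$.
The algebra homomorphism $F^*E\to\sO_X$, $c\otimes u\mapsto cu^p$, is a section of the torsor $F^*P$.
It gives an isomorphism $F^*E\simeq\sO_X\otimes_kR$ with $R=\sO(G^{(p)})$, under which its kernel $J$ is $\sO_X\otimes\mathfrak m_R$.
Let $\fg$ be the restricted Lie algebra of invariant derivations of $R$.
The canonical connection $\nabla$ of $F^*E$ is compatible with the multiplication and with the group action.
Hence
\[
\nabla_v=v\otimes1+\theta(v)
\]
for an $\sO_X$-linear map $\theta\colon T_X(-\log D)\to\sO_X\otimes\fg$.
By numerical flatness, the image of $\theta$ is $\sO_X\otimes\fh$ for a subspace $\fh\subset\fg$.

The integrability of $\nabla$ gives
\[
[\theta(v),\theta(w)]=\theta([v,w])-v(\theta(w))+w(\theta(v)),
\]
so $\fh$ is a Lie subalgebra.
We also have $\nabla_v^p=\nabla_{v^p}$.
By Jacobson's formula, $\theta(v^p)-\theta(v)^p$ is then a linear combination of iterated brackets of $v\otimes1$ and $\theta(v)$, and these lie in $\sO_X\otimes\fh$.
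Thus $\fh$ is a restricted subalgebra, and the subring $R^{\fh}$ killed by $\fh$ has dimension $p^{s-\dim\fh}$.
Its elements are horizontal global sections of $F^*E$.
By Cartier descent they come from $H^0(X,E)=k$.
Therefore $\fh=\fg$.

It follows that the transpose $J/J^2=\sO_X\otimes\fg^\vee\to\Omega_X(\log D)$ of $\theta$ is the inclusion of a trivial subbundle $W$.
The elements $w_i=1\otimes u_i-a_i\otimes1$ give a local basis of $J/J^2$.
We have $\nabla_vw_i=-v(a_i)$, while the operator $v\otimes 1$ on $\sO_X\otimes_kR$ preserves $J$.
So $w_i$ is mapped to $-da_i$, as required.

By Lemma~\ref{lem:param} and \eqref{eq:local}, $P$ is smooth, and the local equations of the components of $D$, together with the $u_i$, are part of a regular system of parameters on $P$.
We obtain an exact sequence
\[
0\to f^*\bigl(\Omega_X(\log D)/W\bigr)\to\Omega_P(\log f^*D)\to\Omega_{P/X}\to0.
\]
Since $f$ is a torsor, $\Omega_{P/X}$ is free.
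This proves (1).

(2) A fiber of $f$ is isomorphic to $G$ and lies in a smooth $n$-fold, which gives the inequality.
The equality holds because $f$ is a universal homeomorphism followed by an \'etale cover.

(3) Let $V$ be numerically flat on $P$.
Using $P\times_XP\simeq P\times G$ and a composition series of the $\sO(G)$-module $\sO(G)$, we see that $f^*f_*V$ is an iterated extension of bundles $g^*V$ with $g\in G(k)$.
So $f_*V$ is numerically flat.
As $V$ is a quotient of $f^*f_*V$, the map $\pi(P)\to\pi$ is a closed immersion \cite[Proposition~2.21]{DM82}.
Its composite with $\pi\to G$ is trivial because the torsor $f^*P$ is trivial.
\end{proof}

\subsection{The \'etale part}

\begin{prop}\label{prop:count}
There is a constant $C$ such that $|G(\F_q)|\le C$ for every finite \'etale quotient $G$ of $\pi$ defined over $\F_q$.
\end{prop}

\begin{proof}
We may assume $n>0$.
Put $d=L^n$.
Let $V$ be numerically flat on $X$, and let a nonzero section of $V\otimes L^m$ have order $r$ at $x$.
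Cutting by general members of $|L|$ through $x$, we find a curve of degree at most $d$, smooth at $x$, on which the section still has order $r$.
On its normalization we get a nonzero map $\sO(rx)\otimes L^{-m}\to V$.
Therefore
\begin{equation}\label{eq:order}
r\le md,\qquad\text{and hence}\qquad h^0(X,V\otimes L^m)\le(md+1)^n\operatorname{rank}V.
\end{equation}

Let $(Y,y)\to(X,x)$ be the cover given by $G$, and let $\varphi_Y$ be its $q$-power Frobenius.
Let $Z=(Y\times Y)/G$ be the quotient by the diagonal action.
It is an \'etale cover of $X\times X$ of degree $|G|$.
Let $H$ be the pullback of $L\boxtimes L$ to $Z$.
Let $\Delta$ and $\Sigma$ be the images in $Z$ of the diagonal and of the graph of $\varphi_Y$.

The subvariety $\Delta$ is isomorphic to $X$, its conormal bundle is $\Omega_X$, and $H|_\Delta=L^2$.
The subvariety $\Sigma$ is a connected component of the inverse image of the graph of $\varphi$.
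So the first projection $\nu\colon\Sigma\to X$ is \'etale, the conormal bundle of $\Sigma$ is $\nu^*\varphi^*\Omega_X$, and $H|_\Sigma=\nu^*L^{q+1}$.
Since $G(\F_q)$ commutes with $\varphi_Y$, the surjection $Y\to\Sigma$ is invariant under $G(\F_q)$.
Thus
\[
\deg\nu\le|G|/|G(\F_q)|.
\]
Finally, $\Delta$ and $\Sigma$ meet transversally at the image of $(y,y)$, because $d\varphi=0$.

Let $0\ne\sigma\in H^0(Z,H^m)$ have order $i$ along $\Delta$ and order $j$ along $\Sigma$.
Its leading term along $\Delta$ is a nonzero section of
\[
\Sym^i\Omega_X\otimes L^{2m}\subset\Sym^i\bigl(\Omega_X(\log D)\bigr)\otimes L^{2m}.
\]
Take local coordinates $(u,v)$ at the image of $(y,y)$ with $\Delta=\{u=0\}$ and $\Sigma=\{v=0\}$.
As $\sigma\in(v)^j$, the leading term vanishes at $x$ to order at least $j$.
So $j\le2md$ by \eqref{eq:order}, whatever the value of $i$.

We now filter $H^0(Z,H^m)$ by the order along $\Sigma$ and apply \eqref{eq:order} again:
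\begin{align*}
h^0(Z,H^m)
&\le\sum_{j=0}^{2md}h^0\Bigl(X,\nu_*\sO_\Sigma\otimes\varphi^*\Sym^j\bigl(\Omega_X(\log D)\bigr)\otimes L^{(q+1)m}\Bigr)\\
&\le\deg\nu\cdot(2md+1)^n\bigl((q+1)md+1\bigr)^n.
\end{align*}
As $m\to\infty$, the left side is asymptotic to $|G|(d/n!)^2m^{2n}$.
We conclude that $|G(\F_q)|\le(n!)^2d^{2n-2}(2q+2)^n$.
\end{proof}

\begin{lem}\label{lem:analytic}
Assume $\virr(X)=0$.
Let $K\subset\Gamma$ be a closed normal subgroup with $\Phi(K)=K$.
If $\Gamma/K$ is a $p$-adic Lie group, then it is finite.
\end{lem}

\begin{proof}
Suppose that the Lie algebra $\mathfrak l$ of $\Gamma/K$ is nonzero.
By Lemma~\ref{lem:comm}, no open subgroup of $\Gamma$ surjects onto $\Z_p$.
So $\mathfrak l$ is perfect, and its quotient $\mathfrak s$ by the radical is nonzero.
Some power $\Phi^m$ acts on $\mathfrak s$ by an element of the adjoint group, and such an element has eigenvalue $1$.
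Hence $\Phi^m$ fixes a nonzero vector of $\mathfrak l$.
By exponentiating, it fixes an infinite subgroup of $\Gamma/K$.
The open characteristic subgroups of $\Gamma/K$ form a basis of neighborhoods of $1$.
The corresponding quotients $G$ are defined over $\F_q$, and $|G(\F_{q^m})|$ is unbounded.
This contradicts Proposition~\ref{prop:count} over $\F_{q^m}$.
\end{proof}

\subsection{The identity component}
We call a closed subgroup scheme of $\pi^0$ \emph{admissible} if it is normal in $\pi$ and defined over $\F_q$.
For closed normal subgroups $M,N$ of an affine group scheme, $[M,N]$ denotes the smallest closed normal subgroup through which the commutator morphism on $M\times N$ factors.
Put $\gamma_1=\pi^0$ and $\gamma_{i+1}=[\pi^0,\gamma_i]$.
These subgroups are admissible.
By Proposition~\ref{prop:torsor}(2), every finite quotient $G$ of $\pi$ over $\F_q$ satisfies
\begin{equation}\label{eq:kernel}
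|\ker(\Phi^a\colon G\to G)|\le q^{an}\qquad(a\ge0).
\end{equation}

\begin{lem}\label{lem:chain}
If $S_1\supset S_2\supset\cdots$ are admissible, then $S_i/S_{i+1}$ is finite for some $i$.
\end{lem}

\begin{proof}
Let $S$ be admissible, and let $\bar S$ run over its images in the finite quotients of $\pi$ over $\F_q$.
The index $[\bar S:\Phi\bar S]$ is non-decreasing, and is at most $q^n$ by \eqref{eq:kernel}.
Once it is maximal, $\Phi S$ is the inverse image of $\Phi\bar S$.
So $S/\Phi S$ is a finite scheme of length $\lambda(S)\le q^n$.

Suppose that all $S_i/S_{i+1}$ are infinite.
The Lie algebra of $\pi/S_i$ has dimension at most $n$, so it injects into the Lie algebra of some finite quotient.
Hence there is a finite quotient $\pi/U$ over $\F_q$ such that the image of $U$ in $\pi/S_i$ has zero Lie algebra for all $i\le q^n+1$.
On these images $\Phi$ has trivial kernel.
Replace each $S_i$ by $S_i\cap U$.
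Then, for $i\le q^n$, the group $S_i/S_{i+1}$ is nontrivial and $\Phi$ has trivial kernel on it.

For such $i$ we have $S_{i+1}\cap\Phi S_i=\Phi S_{i+1}$.
Thus $S_{i+1}/\Phi S_{i+1}\to S_i/\Phi S_i$ is a closed immersion.
It is not an isomorphism, since $\Phi$ cannot be surjective on the nontrivial connected profinite group scheme $S_i/S_{i+1}$.
So $\lambda(S_{i+1})<\lambda(S_i)$ for all $i\le q^n$, which is absurd.
\end{proof}

\begin{prop}\label{prop:nilp}
The group scheme $\gamma_i$ is finite for some $i$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:chain}, there is $N=\gamma_i$ such that $N/[\pi^0,N]$ is finite.
Choose $c$ with $\Phi^cN\subset[\pi^0,N]$.
Let $N_a$ and $\Pi_a$ be the smallest closed normal subgroups of $\pi$ containing $\Phi^aN$ and $\Phi^a\pi^0$, respectively.
They form decreasing sequences of admissible subgroups, and their images in any given finite quotient of $\pi$ are trivial for large $a$.
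Moreover, $N_{a+1}$ is the normal closure of $\Phi N_a$.
Applying $\Phi^a$ to the inclusion above gives
\begin{equation}\label{eq:commutator}
N_{a+c}\subset[\Pi_a,N_a].
\end{equation}

The group $N/N_a$ is killed by $\Phi^a$, so it is finite of order at most $q^{an}$ by \eqref{eq:kernel}.
Consequently
\[
|N_a/N_{a+c+1}|\le q^{(c+1)n}
\]
for infinitely many $a$.
For these $a$, conjugation makes the coordinate ring of $N_a/N_{a+c+1}$ a representation of $\pi$ over $\F_q$ of bounded dimension.
By \eqref{eq:finite}, all these representations factor through a single finite quotient of $\pi$.
So there is such an $a$ for which $\Pi_a$ acts trivially, that is, $[\Pi_a,N_a]\subset N_{a+c+1}$.
By \eqref{eq:commutator}, $N_{a+c}=N_{a+c+1}$.
The sequence $(N_b)$ is then constant for $b\ge a+c$, and hence $N_{a+c}$ is trivial.
Therefore $N$ is finite.
\end{proof}

\begin{prop}\label{prop:exponent}
If $\virr(X)=0$, then $\pi^0/\gamma_2$ is killed by a power of $p$.
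\end{prop}

\begin{proof}
Write $\Lambda=\pi^0/\gamma_2$ additively.
By Lemma~\ref{lem:chain}, some $p^i\Lambda/p^{i+1}\Lambda$ is finite.
Multiplication by $p$ maps each of these quotients onto the next one.
After increasing $i$, we may assume that they all have the same finite order from $i$ on.
Then the groups $H_j=p^i\Lambda/p^{i+j}\Lambda$, with the maps $p\colon H_j\to H_{j+1}$, form a $p$-divisible group $H$.

Conjugation gives a continuous homomorphism $\Gamma\to\End(H)^\times$, and $\End(H)$ is a finite free $\Z_p$-module.
The kernel $K$ is Galois stable, because the action of $\pi$ on each $H_j$ is defined over $\F_q$.
By Lemma~\ref{lem:analytic}, $\Gamma/K$ is finite.
Let $Y\to X$ be the corresponding \'etale cover.
The surjection $p^i\colon\Lambda\to H_j$ makes $H_j\rtimes(\Gamma/K)$ a finite quotient of $\pi=\pi^0\rtimes\Gamma$.
The associated torsor is an $H_j$-torsor over $Y$ with only constant global functions.
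By Lemma~\ref{lem:comm}, $|H_j|$ is bounded, so $H=0$.
Thus $p^i\Lambda=p^{i+1}\Lambda$.
Every finite quotient of $p^i\Lambda$ is killed by a power of $p$, so $p^i\Lambda=0$.
\end{proof}

\section{Toric fibrations over abelian varieties}

This section proves Theorem~\ref{thm:main} for flat pairs.
We begin over $\overline{\F}_p$, with the case $\virr(X)=0$.

\begin{prop}\label{prop:noboundary}
Let $(X,0)$ be a flat pair of dimension $n>0$ over $\overline{\F}_p$.
Then $\virr(X)>0$.
\end{prop}

\begin{proof}
Suppose that $\virr(X)=0$.
By Proposition~\ref{prop:nilp}, some $\gamma_{c+1}$ injects into a finite quotient of $\pi$.
By Proposition~\ref{prop:torsor}, we may replace $X$ by the corresponding torsor and assume that $\gamma_{c+1}=1$.
By Proposition~\ref{prop:exponent}, $\pi^0/\gamma_2$ is killed by some $p^t$.
We use the notation $L$ and $\varphi$ of Section~\ref{sec:pi}.

Fix $a>0$, and put $Q=q^a$ and $E=\varphi^a_*L$.
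The rank of $E$ is $r=Q^n$.
The powers of the ideal of the diagonal give a filtration of $\varphi^{a*}E\otimes L^{-1}$.
Its graded pieces are those of the quotient of $\Sym\Omega_X$ by the $Q$-th powers of $1$-forms, namely the cokernels of
\[
F_Q^*\Omega_X\otimes\Sym^{j-Q}\Omega_X\to\Sym^j\Omega_X,
\]
where $F_Q$ is the absolute $Q$-power Frobenius.
So $\varphi^{a*}E\otimes L^{-1}$ is numerically flat.
It follows that $\mathcal End(E)$ is numerically flat and that
\begin{equation}\label{eq:c1}
Q\,c_1(E)\equiv rL.
\end{equation}
The action of $\pi$ on the algebra $\End(E\otimes k(x))$ is a homomorphism $\pi\to\mathrm{PGL}_r$.
Let $G$ be its finite image, and let $\widetilde G\subset\mathrm{GL}_r$ be the inverse image of $G$.
The $\mathrm{PGL}_r$-torsor of $E$ reduces to $G$, so the frame bundle of $E$ reduces to $\widetilde G$.

We construct a character $\chi$ of $\widetilde G$ whose weight $w$ on the scalars $\Gm$ satisfies
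\begin{equation}\label{eq:weight}
0<w\le p^{t(c+1)}.
\end{equation}
Let $K=K_1$ be the identity component of $\widetilde G$, and put $K_{i+1}=[K,K_i]$.
Then $K_{c+1}\subset\Gm$ and $K_{c+2}=1$, and $K/\Gm K_2$ is killed by $p^t$.
For $i\ge2$, the commutator $K\times K_{i-1}\to K_i/K_{i+1}$ is bimultiplicative.
So the centralizer of $K_{i-1}/K_{i+1}$ in $K$ contains $\Gm K_2$, and hence all $p^t$-th powers.
This gives $[g,h]^{p^t}=[g^{p^t},h]=1$ in $K_i/K_{i+1}$, for points $g$ of $K$ and $h$ of $K_{i-1}$ with values in any $k$-algebra.
Thus $p^t$ kills $K_i/K_{i+1}$, and $p^{tc}$ kills $K_2$.
In particular, $\Gm\cap K_2=\mu_{p^j}$ with $j\le tc$.
Now consider the composite
\[
K\longrightarrow K/K_2\xrightarrow{\ p^t\ }\Gm/\mu_{p^j}\xrightarrow{\ p^j\ }\Gm.
\]
It is a character of weight $p^{t+j}$, invariant under conjugation by $\widetilde G$.
Since $r$ is a power of $p$, the map $\mathrm{SL}_r(k)\to\mathrm{PGL}_r(k)$ is bijective.
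So $\widetilde G$ is the semidirect product of $K$ and the finite group $\widetilde G(k)\cap\mathrm{SL}_r(k)$.
Extending the character trivially on this finite group, we obtain $\chi$.

Let $M$ be the line bundle associated with $\chi$.
The character $\chi^r\det^{-w}$ factors through $G$, so it has finite order.
Thus $rM\equiv w\,c_1(E)$, and \eqref{eq:c1} gives $QM\equiv wL$.
Intersecting with $L^{n-1}$ shows that $q^a$ divides $wL^n$.
For large $a$ this contradicts \eqref{eq:weight}.
\end{proof}

\begin{lem}\label{lem:split}
Let $(X,D)$ be a flat pair over $\overline{\F}_p$ such that $\pi^0$ is trivial and $\Omega_X(\log D)$ is free.
Then $X$ is globally $F$-split.
\end{lem}

\begin{proof}
Put $\mathcal T=T_X(-\log D)$ and $\fg=H^0(X,\mathcal T)$, so that $\mathcal T=\sO_X\otimes\fg$.
The residue along a component $D_i$ is a linear form on $H^0(X,\Omega_X(\log D))=\fg^\vee$, hence an element $v_i\in\fg$.
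In local coordinates adapted to $D$, with $D_i=\{x_i=0\}$, we have $v_i\equiv x_i\partial_i$ modulo $x_i\mathcal T$.
The subsheaf $x_i\mathcal T$ is a restricted Lie ideal of $\mathcal T$.
Modulo this ideal, $x_i\partial_i$ is central and equal to its $p$-th power.
An element of $\fg$ is determined by its class modulo $x_i\mathcal T$.
So $v_i$ is central in $\fg$ and $v_i^p=v_i$.
The span $\ft$ of the $v_i$ is therefore a restricted ideal.

Let $(V,\rho)$ be a faithful finite-dimensional restricted representation of $\fg/\ft$.
The formula $\nabla_v=v\otimes1+1\otimes\rho(v)$, for $v\in\fg$, defines an integrable logarithmic connection on $\sO_X\otimes V$ with zero $p$-curvature.
Its residues $\rho(v_i)$ vanish, so it has no poles.
By Cartier descent, it is the canonical connection on the Frobenius pullback of a vector bundle $E$.
This bundle is numerically flat.
As $\pi^0=1$, it is trivial on an \'etale cover $Y$.
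Then $\sO_Y\otimes V$ has a basis of horizontal global sections.
Its space of global sections is $V$, so $\rho=0$.
Hence $\fg=\ft$.

The operator $\prod_i(1-v_i^{p-1})$ on $\sO_X$ is $\sO_X^p$-linear and fixes $1$.
Its image is killed by all the $v_i$, which generate $\mathcal T$.
So the image is $\sO_X^p$, and the operator is a Frobenius splitting.
\end{proof}

\begin{prop}\label{prop:toric}
Let $(X,D)$ be a flat pair over $\overline{\F}_p$ with $\virr(X)=0$.
Assume that some stratum $Z$ has an \'etale cover by an abelian variety $B$, possibly a point.
Then $(X,D)$ is a toric pair.
\end{prop}

\begin{proof}
Take the image of $0\in B$ as base point.
Let $G$ be a finite quotient of $\pi$, with torsor $P$, and let $H\subset G$ be the image of $\pi(B)$.
By Proposition~\ref{prop:torsor}(1), $P\times_XB$ is smooth.
Its ring of global functions is $\sO(H\backslash G)$, which is therefore reduced.
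This means that $G^0\subset H$.
Now $\pi(B)=\varprojlim B[m]$ by \cite{Nor83}, so $G^0$ is a quotient of some $B[m]^0$.
It follows that $\pi^0$ is commutative.
By Proposition~\ref{prop:exponent} it is killed by some $p^t$, and then $|G^0|\le p^{2t\dim B}$ for all $G$.
Thus $\pi^0$ is finite.

Choose $G$ such that $\pi^0\to G$ is injective.
By Proposition~\ref{prop:torsor}(3), $\pi(P)^0$ is trivial.
So the log cotangent bundle of $P$ becomes free on a Galois \'etale cover $P'$, and $\pi(P')^0$ is again trivial.
By Lemma~\ref{lem:split} and Theorem~\ref{thm:AWZ}(1), an \'etale cover $Y$ of $P'$ is a toric fibration over an abelian variety, with the inverse image of $D$ as toric boundary.
The base is a point, since $\virr(Y)=\virr(X)=0$.
Hence $Y$ is toric and $\chi(Y,\sO_Y)=1$.
By \eqref{eq:chi}, each of the morphisms $Y\to P'\to P\to X$ has degree one.
\end{proof}

The next lemma allows induction along the Albanese morphism.

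\begin{lem}\label{lem:add}
Let $a\colon X\to A$ be a smooth projective morphism with connected fibers onto an abelian variety over $\overline{\F}_p$.
Suppose that $\virr(F)=m<\infty$ for every closed fiber $F$.
Then $\virr(X)\ge\dim A+m$.
\end{lem}

\begin{proof}
Fix an odd prime $\ell\ne p$.
Call a Galois \'etale cover $F'\to F$ \emph{minimal} if $\irr(F')=m$ and its group acts faithfully on $H^1(F',\Q_\ell)$.
To obtain one, take a Galois cover $F''$ with $\irr(F'')=m$ and divide by the kernel of the action on $H^1(F'',\Q_\ell)$.
Any minimal cover dominated by $F''$ is this quotient, so minimal covers are unique up to isomorphism.
By Minkowski's lemma, the group of a minimal cover acts faithfully on $H^1(F',\Z_\ell)/\ell$, and hence on $H^1(F',\F_\ell)$.

By proper base change, the minimal cover of a closed fiber extends to a Galois cover $\nu\colon Y\to X_U$, with group $G$, over a connected \'etale neighborhood $U$ in $A$.
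Let $h\colon Y\to U$ be the projection.
As $R^1h_*\Q_\ell$ is lisse, all closed fibers of $h$ are minimal covers.
By uniqueness and proper base change, any two such families are isomorphic \'etale locally on the base.
Two isomorphisms differ locally by an element of $G$, and so induce the same isomorphism of the sheaves
\[
\bigl(\nu_*h^*R^1h_*\F_\ell\bigr)^G.
\]
These sheaves therefore glue to a local system $\mathbb V$ on $X$.
On a closed fiber $F$, the kernel of its monodromy defines the minimal cover.

Replace $X$ by an \'etale cover trivializing $\mathbb V$, and $a$ by the Stein factorization, whose base is an \'etale cover of $A$.
Now $R^1a_*\Q_\ell$ has rank $2m$.
By Deligne's theorem \cite[1.3.9 and 3.4.13]{Del80}, the identity component of its geometric monodromy group is semisimple.
The fundamental group of $A$ is abelian, so the monodromy is finite.
After a further \'etale base change, $R^1a_*\Q_\ell$ is constant.
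The map $H^2(A,\Q_\ell)\to H^2(X,\Q_\ell)$ is injective because $a$ is projective and surjective.
The Leray spectral sequence thus gives $b_1(X)=2\dim A+2m$.
\end{proof}

\begin{thm}\label{thm:flat}
Let $(X,D)$ be a flat pair over an algebraically closed field $k$ of any characteristic.
\begin{enumerate}
\item We have $\virr(X)=\delta(X,D)$.
If this number is zero, then $(X,D)$ is a toric pair.
\item If $f\colon Y\to X$ is an \'etale cover with $\irr(Y)=\delta(X,D)$, then the Albanese morphism of $Y$ is a toric fibration with toric boundary $f^*D$.
\end{enumerate}
\end{thm}

\begin{proof}
We first prove (1) for $k=\overline{\F}_p$, by induction on $n=\dim X$.
We may assume $n>0$.
Suppose that $\virr(X)=0$.
Then $D\ne0$ by Proposition~\ref{prop:noboundary}.
A minimal stratum $Z$ gives a flat pair $(Z,0)$ of smaller dimension.
By induction, $Z$ has an \'etale cover $B$ with $\irr(B)=\dim B$, and $B$ is an abelian variety by Lemma~\ref{lem:alb}.
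By Proposition~\ref{prop:toric}, $(X,D)$ is a toric pair, and in particular $\delta(X,D)=0$.

Suppose that $\virr(X)>0$.
Passing to an \'etale cover, we may assume that $\irr(X)>0$.
By Lemma~\ref{lem:alb} and induction, every closed Albanese fiber $F$ has $\virr(F)=\delta(X,D)-\irr(X)$.
Lemma~\ref{lem:add} gives $\virr(X)\ge\delta(X,D)$, and Lemma~\ref{lem:alb} gives the opposite inequality.

Now let $k$ be arbitrary.
Spread out $X$, the components of $D$ and an ample divisor $H$ to a relative snc pair $(\mathcal X,\mathcal D)$, projective over $S=\Spec R$, where $R\subset k$ is a finitely generated subring.
Slope semistability is an open condition (see \cite[\S2.3]{HL10}), and Chern numbers are constant.
After shrinking $S$, the log cotangent bundle of each geometric fiber is therefore $H$-semistable with $\mathrm{ch}_1\cdot H^{n-1}=\mathrm{ch}_2\cdot H^{n-2}=0$.
For log cotangent bundles in positive characteristic, these conditions imply numerical flatness \cite[Proposition~2.2]{EY23}.
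So the geometric fiber over a closed point $s\in S$ is a flat pair over some $\overline{\F}_p$, with the same value of $\delta$.

This fiber has an \'etale cover with $b_1=2\delta(X,D)$.
The cover extends over the strict henselization of $S$ at $s$, and $\Spec k\to S$ factors through this henselization.
By smooth and proper base change, we get an \'etale cover of $X$ with the same $b_1$.
Hence $\virr(X)=\delta(X,D)$.
If this number is zero, the fiber over $s$ is a toric pair, and so is $(X,D)$ by Theorem~\ref{thm:AWZ}(2).

For (2), Lemma~\ref{lem:alb} and (1) show that the closed Albanese fibers of $(Y,f^*D)$ are toric pairs.
We conclude by Theorem~\ref{thm:AWZ}(2).
\end{proof}

\section{Complete toroidal case}

It remains to remove projectivity and smoothness.
We first show that a complete snc pair with numerically flat log cotangent bundle becomes projective after blowing up strata.

\begin{lem}\label{lem:nef}
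Let $(X,D)$ be a complete snc pair with $\Omega_X(\log D)$ numerically flat.
An effective divisor $M$ containing no stratum is nef.
\end{lem}

\begin{proof}
Let $C$ be a curve, and let $Z$ be the smallest stratum containing it.
Then $C\not\subset D_Z$.
The equation of $M$ restricts to a nonzero section on $Z$.
Let $i$ be the least order of this section at a closed point of $C$.
Its $i$-th jet is a nonzero section of $(\Sym^i\Omega_Z\otimes\sO(M))|_C$, and hence of $\bigl(\Sym^i(\Omega_Z(\log D_Z))\otimes\sO(M)\bigr)|_C$.
Since $\Omega_Z(\log D_Z)$ is numerically flat by \eqref{eq:strata}, we get $M\cdot C\ge0$.
\end{proof}

\begin{prop}\label{prop:proj}
Let $(X,D)$ be a complete snc pair with $\Omega_X(\log D)$ numerically flat.
There is a sequence of blow-ups of strata $\mu\colon(X',D')\to(X,D)$ such that $X'$ is projective.
Here $D'$ is the reduced inverse image of $D$.
\end{prop}

\begin{proof}
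Cover $X$ by finitely many affine open sets $U_i$, and let $B_i$ be the reduced divisor $X\setminus U_i$.
By Chow's lemma, there is a birational morphism $\nu\colon X''\to X$ from a normal projective variety.
Choose a Cartier divisor $H$ on $X''$ such that all the systems $|H-\nu^*B_i|$ are base point free.
They push forward to linear subsystems of $|\nu_*H-B_i|$, with base ideals $\mathfrak b_i$.
For every divisorial valuation $v$ we have $v(\mathfrak b_i)=v(\nu^*\nu_*H-H)$, which is independent of $i$.

We use a theorem of Tevelev \cite{Tev07}, in the form proved by Koll\'ar \cite{Kol19} for snc pairs over any field.
It says that, after a sequence of blow-ups of strata, the pullback of a given nonzero ideal is the product of the ideal of a divisor supported on the boundary and an ideal whose zero set contains no stratum.
Apply it to $\prod_i\mathfrak b_i$, and let $\mu\colon X'\to X$ be the resulting morphism.
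Then $\mathfrak b_i\sO_{X'}=\sO(-E)\cdot\mathfrak c_i$, where $E$ is supported on $D'$ and independent of $i$, and the zero set of $\mathfrak c_i$ contains no stratum.
Put $M=\mu^*\nu_*H-E$.
Each system $|M-\mu^*B_i|$ has a member containing no stratum.
By Lemma~\ref{lem:nef}, $M-\mu^*B_i$ is nef.

Let $N$ be a $\mu$-ample divisor.
There are $a,b>0$ such that, for every $i$, the system $|aN+b\mu^*B_i|$ defines an immersion on $\mu^{-1}(U_i)$.
Given a point $y$ on a curve $C\subset X'$, choose $i$ with $\mu(y)\in U_i$.
Some member of this system passes through $y$ and does not contain $C$.
Therefore
\[
(aN+bM)\cdot C\ge(aN+b\mu^*B_i)\cdot C\ge\operatorname{mult}_yC.
\]
By Seshadri's criterion for complete schemes \cite[Theorem~I.7.1]{Har70}, $aN+bM$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1).
After an \'etale cover of $A$, the torus is split.
Then $\Omega_Y(\log f^*D)$ is an extension of the free bundle of relative logarithmic forms by the pullback of $\Omega_A$.
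So (2) holds.

Assume (2).
Take a toroidal resolution \cite[Theorem~5.10]{Niz06}, blow up further to make the boundary snc, and apply Proposition~\ref{prop:proj}.
We obtain $\mu\colon(X',D')\to(X,D)$ with $(X',D')$ a projective snc pair.
It is an isomorphism over $X\setminus D$, and $D'$ is the reduced inverse image of $D$.
Each step is \'etale locally a proper birational toric morphism.
So each step preserves the log cotangent bundle under pullback, and its reduced fibers are connected unions of toric varieties.
In particular, $(X',D')$ is a flat pair.

By Theorem~\ref{thm:flat}, there is a Galois \'etale cover $Y'\to X'$ whose Albanese morphism $Y'\to A$ is a toric fibration.
The Galois group $G$ acts on the variety $A$.
The stabilizer of a point of $A$ acts freely on a smooth projective toric variety, so it is trivial by \eqref{eq:chi}.
Thus $A\to A/G$ is \'etale and $Y'=X'\times_{A/G}A$.
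Since $A/G$ contains no rational curve, the morphism $X'\to A/G$ descends through each step of $\mu$ to $X\to A/G$.
Put $Y=X\times_{A/G}A$.
Then $f\colon Y\to X$ is an \'etale cover and $Y'\to Y$ is the base change of $\mu$.

After an \'etale base change on $A$, we have $Y'=\mathcal P\times^TF'$ with $T$ a split torus, $\mathcal P\to A$ a $T$-torsor and $F'$ a complete toric variety.
Consider the composite $h\colon\mathcal P\times F'\to Y'\to Y$.
By the rigidity lemma, the set of curves in $F'$ contracted by $h(u,-)$ does not depend on $u\in\mathcal P(k)$.
Let $F'\to F$ be the Stein factorization of one of the maps $h(u,-)$.
It maps $T$ isomorphically onto an open subset of the normal variety $F$.
By Blanchard's lemma \cite[Theorem~7.2.1]{Bri17}, the action of $T$ descends to $F$, so $F$ is toric.

The morphism $h$ contracts the fibers of $\mathcal P\times F'\to\mathcal P\times F$, and therefore induces $\mathcal P\times^TF\to Y$.
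This is a proper birational morphism over $A$ which contracts no curve.
As $Y$ is normal, it is an isomorphism.
It identifies $\mathcal P$ with $Y\setminus f^*D$, which proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
A complete toric variety is rationally chain connected, is simply connected, and has $H^i(\sO)=0$ for $i>0$.
So (1) implies the other conditions.

Conversely, take $f\colon Y\to X$ and $Y\to A$ as in Theorem~\ref{thm:main}.
If $A$ is a point, then $\chi(Y,\sO_Y)=1$, so $f$ is an isomorphism by \eqref{eq:chi} and (1) holds.
Suppose that $\dim A>0$.
A chain of rational curves starting at $f(y)$ lifts to a chain starting at $y$, which stays in one fiber of $Y\to A$.
So (2) fails.
The \'etale fundamental group of $Y$ surjects onto that of $A$, so (3) fails.
Finally $\chi(Y,\sO_Y)=\chi(A,\sO_A)=0$, so (4) fails by \eqref{eq:chi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
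Let $x,z$ be the torus coordinates of $\mathbb P^1\times\mathbb P^1$, and put $t=z-1$.
Let $X$ be the blow-up of the ideal $(x,t^p)$ at the point $(x,z)=(0,1)$, and let $D$ be the strict transform of the toric boundary.
Away from the exceptional curve, $dx/x$ and $dz/z$ form a basis of $\Omega_X(\log D)$.
One chart of the blow-up is smooth, with coordinates $t,w$, where $x=t^pw$ and $D=\{w=0\}$.
There
\[
dx/x=dw/w,\qquad dz/z=dt/(1+t),
\]
so the two forms are again a basis.
This chart misses a single point of the exceptional curve, namely the origin of the other chart $\{xy=t^p\}$.
That point is a singularity of type $A_{p-1}$ and does not lie on $D$.
Hence $\Omega_{X_{\mathrm{reg}}}(\log D)$ is free.

Every \'etale cover of $X$ is singular at some point outside the inverse image of $D$.
In a toric fibration over an abelian variety, however, the complement of the toric boundary is smooth.
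\end{proof}

\begin{thebibliography}{AWZ21}

\bibitem[AWZ21]{AWZ21} P.~Achinger, J.~Witaszek and M.~Zdanowicz, \emph{Global Frobenius liftability I}, J. Eur. Math. Soc. \textbf{23} (2021), 2601--2648.

\bibitem[Bom74]{Bom74} E.~Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki, Exp.~430, Lecture Notes in Math. 383, Springer, 1974.

\bibitem[Bri17]{Bri17} M.~Brion, \emph{Some structure theorems for algebraic groups}, Proc. Sympos. Pure Math. \textbf{94}, Amer. Math. Soc., 2017.

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[DM82]{DM82} P.~Deligne and J.~S.~Milne, \emph{Tannakian categories}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[DPS94]{DPS94} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

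\bibitem[DL22]{DL22} S.~Druel and F.~Lo Bianco, \emph{Numerical characterization of some toric fiber bundles}, Math. Z. \textbf{300} (2022); arXiv:2003.13818.

\bibitem[EY23]{EY23} S.~Ejiri and S.~Yoshikawa, \emph{Varieties in positive characteristic with numerically flat log cotangent bundle}, arXiv:2303.09894.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Har70]{Har70} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Igu55]{Igu55} J.~Igusa, \emph{A fundamental inequality in the theory of Picard varieties}, Proc. Nat. Acad. Sci. U.S.A. \textbf{41} (1955), 317--320.

\bibitem[KW23]{KW23} A.~Kanemitsu and K.~Watanabe, \emph{Projective varieties with nef tangent bundle in positive characteristic}, Compos. Math. \textbf{159} (2023), 1974--1999.

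\bibitem[Kol19]{Kol19} J.~Koll\'ar, \emph{Partial resolution by toroidal blow-ups}, Tunis. J. Math. \textbf{1} (2019); arXiv:1608.02518.

\bibitem[LS77]{LS77} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. \textbf{156} (1977), 73--83.

\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[Lan11]{Lan11} A.~Langer, \emph{On the S-fundamental group scheme}, Ann. Inst. Fourier \textbf{61} (2011), 2077--2119.

\bibitem[Lan26]{Lan26} A.~Langer, \emph{Weak positivity and weak flatness of vector bundles}, arXiv:2609.32751.

\bibitem[MS87]{MS87} V.~B.~Mehta and V.~Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, Compos. Math. \textbf{64} (1987), 191--212.

\bibitem[Mil80]{Mil80} J.~S.~Milne, \emph{\'Etale cohomology}, Princeton Univ. Press, 1980.

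\bibitem[NR98]{NR98} T.~Napier and M.~Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[Niz06]{Niz06} W.~Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006), 1--29.

\bibitem[Nor82]{Nor82} M.~V.~Nori, \emph{The fundamental group-scheme}, Proc. Indian Acad. Sci. Math. Sci. \textbf{91} (1982), 73--122.

\bibitem[Nor83]{Nor83} M.~V.~Nori, \emph{The fundamental group-scheme of an abelian variety}, Math. Ann. \textbf{263} (1983), 263--266.

\bibitem[RS25]{RS25} D.~R\"ossler and S.~Schr\"oer, \emph{Varieties with free tangent sheaves}, arXiv:2503.12585.

\bibitem[Tev07]{Tev07} J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007), 1087--1104.

\bibitem[Win04]{Win04} J.~Winkelmann, \emph{On manifolds with trivial logarithmic tangent bundle}, Osaka J. Math. \textbf{41} (2004), 473--484.

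\end{thebibliography}
\end{document}
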